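\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lm}{\lambda}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{On the local geometries that occur in Ramanujan graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A large Ramanujan graph looks like its universal cover around most vertices. We determine what it can look like around the others. Let $B$ be a finite connected bipartite graph with at least two cycles and universal cover $T$. We prove that an infinite connected cover of $B$ is a rooted limit of finite Ramanujan covers of $B$ if and only if it has the same spectral radius as $T$. For bipartite $d$-regular graphs on $n$ vertices we control the neighbourhood of a prescribed subgraph out to radius $\log_{d-1}n-O(1)$, which is best possible. It follows that, in every degree, Ramanujan graphs attain both the diameter bound $2\log_{d-1}n+O(1)$ of Lubotzky, Phillips and Sarnak and the vertex expansion bound $d/2$ of Kahale. We also obtain non-bipartite Ramanujan graphs with $n^{1/3-\eps}$ copies of any subgraph that satisfies the spectral condition strictly.
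\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

This paper asks which configurations can appear inside a very large graph whose spectrum is as small as possible. Let $B$ be a finite connected graph with at least two cycles. Multiple edges are allowed and loops are not. Write $\rho(X)$ for the norm of the adjacency operator $A=A_X$ on $\ell^2(X)$. Let $T$ be the universal cover of $B$ and put $\rho=\rho(T)$.

A function on a finite cover $G$ of $B$ is \emph{new} if it sums to zero on every fibre. The eigenvalues of $A_G$ on new functions are the new eigenvalues; the others are those of $B$. The cover is \emph{Ramanujan} if its new eigenvalues lie in $[-\rho,\rho]$. A $d$-regular graph is Ramanujan if its eigenvalues lie in $[-2\sqrt{d-1},2\sqrt{d-1}]$, apart from one eigenvalue $d$ and, if the graph is bipartite, one eigenvalue $-d$.

The geometry around a typical vertex is known. The following was proved by Ab\'ert, Glasner and Vir\'ag \cite{AGV} for regular graphs, and by Huang and Rahman \cite[Theorem 1]{HR} in general.
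\begin{itemize}
\item[(A)] Let $G_n$ be finite connected graphs with universal cover $T$ and $|G_n|\to\infty$. If all but $o(|G_n|)$ eigenvalues of $G_n$ lie in $[-\rho,\rho]$, then for each $r$ all but $o(|G_n|)$ of the balls of radius $r$ in $G_n$ are trees.
\end{itemize}
We also use a second result of Huang and Rahman \cite[Theorem 2]{HR}.
\begin{itemize}
\item[(B)] Since $B$ has at least two cycles, $\lm_1(B)>\rho$.
\end{itemize}
In particular Ramanujan covers are connected, because a disconnected cover has $\lm_1(B)$ as a new eigenvalue.

Statement (A) says nothing about the exceptional vertices. Our main theorem describes them completely in the bipartite case. Rooted graphs $(G_n,o_n)$ \emph{converge} to $(X,o)$ if, for each $r$, the balls of radius $r$ about the roots are isomorphic for all large $n$.

\begin{theorem}\label{thm:limits}
Suppose $B$ is bipartite, and let $(X,o)$ be an infinite connected rooted cover of $B$. Then $(X,o)$ is a limit of rooted finite Ramanujan covers of $B$ if and only if $\rho(X)=\rho(T)$.
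\end{theorem}

Thus the infinite Ramanujan graphs over $B$ are exactly the limits of the finite ones. The condition is necessary for a simple reason, and the content of the theorem is that there is no other obstruction.

For regular graphs we can say more. Let $d\ge3$ and $q=d-1$. Let $H$ be a finite simple graph of maximal degree at most $d$, with diagonal degree matrix $D_H$. Its \emph{completion} $\wh H$ is the $d$-regular graph obtained by hanging trees from the vertices of degree less than $d$. We will see that $\rho(\wh H)\le2\sqrt q$ is equivalent to the matrix inequality
\begin{equation}\label{eq:cond}
\sqrt{q}\,A_H\ \preceq\ (d-2)I+D_H .
\end{equation}
If $H$ is $k$-regular, this reads $k-1\le\sqrt{d-1}$.

\begin{theorem}\label{thm:regular}
Let $H$ be as above, and connected.
\begin{enumerate}
\item If $H$ is a subgraph of arbitrarily large $d$-regular Ramanujan graphs, then \eqref{eq:cond} holds.
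\item Suppose $H$ is bipartite and satisfies \eqref{eq:cond}. There is a constant $C$ such that for every large $h$ there is a simple bipartite $d$-regular Ramanujan graph $G$ with $|G|\le Cq^h$ that contains the $h$-neighbourhood of $H$ in $\wh H$ as an induced subgraph. Moreover, $G$ has diameter at least $2h$.
\end{enumerate}
\end{theorem}

The radius in part (2) is optimal up to an additive constant, since the neighbourhood has at least $q^h$ vertices. Let us mention two consequences.

First, a $d$-regular Ramanujan graph on $n$ vertices has diameter at most $2\log_qn+O(1)$, by Lubotzky, Phillips and Sarnak \cite{LPS}. The largest lower bound for an infinite family that we know of is $\frac43\log_qn-O(1)$, due to Sardari \cite{Sa}. Theorem \ref{thm:regular}, with $H$ a single vertex, gives diameter $2\log_qn-O_d(1)$ for every $d\ge3$. So the upper bound is sharp up to an additive constant.

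Second, Kahale \cite{Ka} proved that in a Ramanujan graph a set $W$ of size $o(n)$ has at least $(d/2-o(1))|W|$ neighbours. Let $H$ be a connected simple $d$-regular graph with each edge subdivided once, and let $W$ be its set of original vertices. The function equal to $1$ on $W$ and to $2\sqrt q/d$ elsewhere is a positive null vector of $(d-2)I+D_H-\sqrt qA_H$. Hence \eqref{eq:cond} holds by the Perron--Frobenius theorem, although not strictly. So in every degree there are arbitrarily large Ramanujan graphs containing $W$, which has exactly $d|W|/2$ neighbours, each of them adjacent to two vertices of $W$.

Our last theorem drops bipartiteness and places many copies at once.

\begin{theorem}\label{thm:many}
Suppose that $(d-2)I+D_H-\sqrt q\,A_H$ is positive definite, and let $\eps>0$. For every large $n$ with $dn$ even, there is a simple $d$-regular graph on $n$ vertices with $\max(\lm_2,-\lm_n)<2\sqrt q$ that contains $\lfloor n^{1/3-\eps}\rfloor$ disjoint induced copies of $H$.
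\end{theorem}

For example, in every degree a Ramanujan graph can have $n^{1/3-\eps}$ triangles.

Prescribed subgraphs have been inserted into expanders by Kahale \cite{Ka}, by Alon, Ganguly and Srivastava \cite{AGS} and by McKenzie and Mohanty \cite{MM}. Those graphs are close to Ramanujan, with an error in the eigenvalue bound. Exactly Ramanujan examples have come from arithmetic, in special degrees. Glasner \cite{Gl} found examples with small girth, and Kamber and Kaufman \cite{KK} found examples with certain highly symmetric subgraphs, including ones that attain Kahale's bound. To our knowledge there was no general existence theorem. Huang and Rahman, following \cite{AGV}, also ask whether a \emph{typical} vertex of a Ramanujan graph has a tree neighbourhood of radius $c\log n$. We do not settle that question.

The difficulty in Theorem \ref{thm:limits} is that a Ramanujan graph may leave almost no room below $\rho$, while inserting a subgraph is a perturbation of order one. So we control the Green function at $\rho$ itself. We build a tower of 2-lifts, as in \cite{BL,MSS}, in which the Green function at a few marked edges converges to that of $T$, and approaches it from a chosen direction. The direction is what allows borderline subgraphs, such as the subdivision above.

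Section \ref{sec:reduction} reduces Theorem \ref{thm:limits} to a statement about finite subgraphs. Section \ref{sec:signing} proves the signing theorem that builds the tower, and Section \ref{sec:completion} finishes the proof. Theorems \ref{thm:regular} and \ref{thm:many} are proved in Sections \ref{sec:regular} and \ref{sec:many}. Section \ref{sec:future} lists some open problems.

\section{A reduction of Theorem \ref{thm:limits}}\label{sec:reduction}

\subsection{Green functions of the universal cover}
Let $K$ be a finite graph. For a directed edge $e$, write $\bar e$ for its reverse. Write $e\to f$ if $f$ starts at the head of $e$ and $f\neq\bar e$. Deleting a lift of $e$ splits the universal cover into two trees. The one containing the head, rooted there, is the \emph{branch} of $e$.

Let $z$ exceed the spectral radius of the universal cover. Let $\alpha_e(z)$ be the diagonal entry of $(z-A)^{-1}$ at the root of the branch of $e$. Let $g_v(z)$ be the diagonal entry for the whole cover at a lift of $v$. These are generating functions of closed walks, so they increase when $z$ decreases or the tree is enlarged. The Schur complement formula gives
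\begin{equation}\label{eq:rec}
\frac1{\alpha_e}=z-\sum_{e\to f}\alpha_f,\qquad \frac1{g_v}=z-\sum_{e\text{ from }v}\alpha_e .
\end{equation}
The entry of $(z-A)^{-1}$ between $x$ and $y$ is $g_x$ times the product of the $\alpha_e$ along the path from $x$ to $y$. If $e$ goes from $u$ to $v$, then $1/g_u=1/\alpha_{\bar e}-\alpha_e$. So $\gamma_e=g_u\alpha_e=\alpha_e\alpha_{\bar e}/(1-\alpha_e\alpha_{\bar e})$ does not depend on the orientation, and
\begin{equation}\label{eq:gamma}
\gamma_e(1+\gamma_e)=g_ug_v,\qquad z\,g_v=1+\sum_{e\text{ from }v}\gamma_e .
\end{equation}

Now take $K=B$. From here on, $\alpha_e$ and $g_v$ without an argument denote the limits as $z\downarrow\rho$. Let $M$ be the matrix indexed by directed edges with $M(e,f)=\alpha_e^2$ if $e\to f$, and $M(e,f)=0$ otherwise. The following facts are well known in the study of random walks on trees. We include a proof.

\begin{lemma}\label{lem:tree}
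All $\alpha_e$ and $g_v$ are finite, $\alpha_e\alpha_{\bar e}<1$ for every $e$, and $M$ has spectral radius $1$.
\end{lemma}

\begin{proof}
By \eqref{eq:rec}, $\alpha_e(z)<z$. So the $\alpha_e$ are finite, and \eqref{eq:rec} holds at $z=\rho$ if we allow $1/g_v=0$. For $z>\rho$ the columns of $(z-A_T)^{-1}$ lie in $\ell^2$. Hence the sum of $\prod\alpha_e(z)^2$ over all non-backtracking paths in $B$ converges. Letting $z\downarrow\rho$, the spectral radius of $M$ is at most $1$.

If $u$ is an endpoint of $e$, then $g_u=\infty$ exactly when $\alpha_e\alpha_{\bar e}=1$. By connectivity this happens for all edges or for none. Suppose it happens for all. Then a path and its reverse have reciprocal weights $\prod\alpha_e^2$. So the total weight of the non-backtracking paths of length $k$ is at least their number. That number grows exponentially, as $B$ has two cycles. This contradicts the bound on $M$.

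Finally, suppose the spectral radius of $M$ is less than $1$. The Jacobian of the first system in \eqref{eq:rec} is $I-M$ up to an invertible diagonal factor. By the implicit function theorem the system has a positive solution $\tilde\alpha$ for some $z<\rho$, and by continuity $z>\sum_{e\text{ from }v}\tilde\alpha_e$ for all $v$. Root $T$, and let $f(x)$ be the product of the $\tilde\alpha_e$ along the path from the root to $x$. Then $f>0$ and $A_Tf\le zf$. Schur's test gives $\rho\le z$, a contradiction.
\end{proof}

\subsection{Two facts from linear algebra}
Write $R[S]$ for the principal submatrix of $R$ on a set $S$. Let $L$ be a symmetric matrix that is positive definite on an invariant subspace $\mathcal V$. Let $R$ be its inverse on $\mathcal V$, extended by zero on $\mathcal V^\perp$. For $\xi\in\R^S$,
\begin{equation}\label{eq:var}
\ip{\xi}{R[S]\xi}=\max_{f\in\mathcal V}\ \big(2\ip{\xi}{f|_S}-\ip f{Lf}\big).
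\end{equation}
If $R[S]$ is invertible, the choice $\xi=R[S]^{-1}f|_S$ gives
\begin{equation}\label{eq:var2}
\ip f{Lf}\ge\ip{f|_S}{R[S]^{-1}f|_S}\qquad\text{for } f\in\mathcal V .
\end{equation}

Next, let $Q$ be a fixed symmetric matrix whose least eigenvalue is simple, with unit eigenvector $v$. For small symmetric $P$,
\begin{equation}\label{eq:pert}
\lm_{\min}(Q+P)=\lm_{\min}(Q)+\ip v{Pv}+O(\|P\|^2).
\end{equation}

\subsection{Completions}
A \emph{patch} is a finite connected graph $H$ with a locally injective homomorphism to $B$. A \emph{stub} is a pair $p=(x,e)$, where $x\in H$ and $e$ is a directed edge of $B$ that starts at the image of $x$ and has no lift at $x$ in $H$. We write $U(p)=x$ and $\alpha_p=\alpha_e$. Joining $x$ to the root of a copy of the branch of $e$, for each stub, gives a cover $\wh H$ of $B$, the \emph{completion} of $H$. If $H$ is a subgraph of a connected cover $X$, the inclusion extends to a covering map $\wh H\to X$. Closed walks from a given vertex project injectively under covering maps, so
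\begin{equation}\label{eq:mono}
\rho\le\rho(\wh H)\le\rho(X).
\end{equation}

Let $S$ be the set of stubs and $\Gamma_*=\diag(\alpha_p)_{p\in S}$. For a symmetric matrix $L$ indexed by $S$, define a quadratic form on $\R^S\oplus\R^H$ by
\begin{equation}\label{eq:Q}
Q_L(x,y)=\ip x{Lx}-2\sum_{p\in S}x_p\,y_{U(p)}+\ip y{(\rho-A_H)y}.
\end{equation}
Write $Q_*$ for $Q_L$ with $L=\Gamma_*^{-1}$. Take the Schur complement of $z-A_{\wh H}$ onto $H$ and the roots of the branches. As $z\downarrow\rho$ it decreases to $Q_*$. Hence
\begin{equation}\label{eq:Qpos}
\rho(\wh H)\le\rho\quad\Longleftrightarrow\quad Q_*\succeq0 .
\end{equation}
The matrix of $Q_*$ is irreducible and has nonpositive off-diagonal entries. By the Perron--Frobenius theorem, its least eigenvalue is simple and has a positive eigenvector.

For the $d$-regular tree, $\rho=2\sqrt q$ and every $\alpha_p$ equals $1/\sqrt q$. Minimizing $Q_*$ over $x$ leaves the matrix
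\begin{equation}\label{eq:bethe}
\rho-A_H-\frac{dI-D_H}{\sqrt q}=\frac{(d-2)I+D_H}{\sqrt q}-A_H .
\end{equation}
So \eqref{eq:Qpos} becomes \eqref{eq:cond}, as claimed in the introduction.

\subsection{Reducing Theorem \ref{thm:limits} to patches}

\begin{theorem}\label{thm:patch}
Suppose $B$ is bipartite and $H$ is a patch with $\rho(\wh H)\le\rho$. Then $H$ is an induced subgraph of arbitrarily large Ramanujan covers of $B$, compatibly with the maps to $B$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:limits} from Theorem \ref{thm:patch}]
Suppose $\rho(X)=\rho$, and let $H$ be the ball of radius $r+1$ about $o$. By \eqref{eq:mono}, Theorem \ref{thm:patch} applies to $H$. The vertices within distance $r$ of $o$ have no stubs. So the resulting cover has the same ball of radius $r$ about $o$ as $X$.

Conversely, suppose Ramanujan covers $G_n$ with $N_n$ sheets converge to $X$. Then $N_n\to\infty$. A finitely supported function $f$ on $X$ can be copied to $G_n$ for large $n$. There it is within $O(N_n^{-1/2})$ of a new function in $\ell^2$ norm. Hence $|\ip f{A_Xf}|\le\rho\|f\|^2$, and $\rho(X)\le\rho$. The reverse inequality is in \eqref{eq:mono}.
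\end{proof}

\section{A signing theorem with Green function bounds}\label{sec:signing}

A \emph{signing} $\sigma$ gives each edge of a graph a sign $\sigma_e=\pm1$, and $A_\sigma$ is the signed adjacency matrix. Marcus, Spielman and Srivastava \cite{MSS} proved that some $A_\sigma$ has largest eigenvalue at most the spectral radius of the universal cover. We need the same conclusion together with a bound on the Green function at every vertex. The proof maximizes a log-determinant, in the spirit of barrier arguments such as \cite{BSS}. Algorithmic forms of the signing theorem have appeared recently in \cite{JSS,Xu}, and we claim no priority for the method.

\begin{prop}\label{prop:sign}
Let $K$ be a subgraph of a finite cover of $B$. Let $g^K_v$ be the Green function at $\rho$ of the universal cover of the component of $v$, at a lift of $v$. There is a signing of $K$ such that
\[
\rho-A_\sigma\succ0\qquad\text{and}\qquad(\rho-A_\sigma)^{-1}(v,v)\le g_v^K\quad\text{for all }v .
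\]
\end{prop}

\begin{proof}
The universal covers in question are subtrees of $T$, so $g_v^K<\infty$ by Lemma \ref{lem:tree}. It suffices to prove the statement with $\rho$ replaced by an arbitrary $z>\rho$. Indeed, one signing then works along a sequence $z\downarrow\rho$, and the trace of $(z-A_\sigma)^{-1}$ stays bounded along it. In the rest of this proof, $g_v$ and $\gamma_e$ are the quantities in \eqref{eq:gamma} for $K$ at $z$.

Maximize
\[
\Phi(\sigma,Z)=\log\det(Z-A_\sigma)-\sum_vg_vZ_v
\]
over signings $\sigma$ and diagonal matrices $Z$ with $Z-A_\sigma\succ0$. Hadamard's inequality gives $\Phi\le\sum_v(\log Z_v-g_vZ_v)$, and $\Phi\to-\infty$ as $Z-A_\sigma$ becomes singular. So the maximum is attained. At a maximum put $R=(Z-A_\sigma)^{-1}$. Differentiating in $Z_v$ gives $R(v,v)=g_v$.

Let $\sigma'$ be obtained by changing the sign of one edge $e=uv$. Then
\[
\frac{\det(Z-A_{\sigma'})}{\det(Z-A_\sigma)}=\big(1+2\sigma_eR(u,v)\big)^2-4g_ug_v .
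\]
Suppose $\sigma_eR(u,v)>\gamma_e$. By \eqref{eq:gamma} the ratio then exceeds $1$. The matrix $A_\sigma-A_{\sigma'}$ has only one negative eigenvalue, so $Z-A_{\sigma'}$ has at most one nonpositive eigenvalue. Its determinant is positive, so it is positive definite. Then $\Phi(\sigma',Z)>\Phi(\sigma,Z)$, which is impossible.

Thus $\sigma_eR(u,v)\le\gamma_e$ for all edges. The diagonal of the identity $(Z-A_\sigma)R=I$ gives
\[
Z_vg_v=1+\sum_{e=vu}\sigma_eR(u,v)\le1+\sum_{e\text{ from }v}\gamma_e=z\,g_v .
\]
So $Z\preceq zI$. Hence $z-A_\sigma\succ0$ and $(z-A_\sigma)^{-1}\preceq R$.
\end{proof}

Call a finite cover $G$ of $B$ \emph{strict} if $\rho-A_G$ is positive definite on new functions. Let $R_G$ be its inverse there, extended by zero. When $B$ is bipartite the new spectrum is symmetric, so strict covers are Ramanujan.

A signing of $G$ defines a 2-lift $\tilde G$ on $V(G)\times\{0,1\}$, in which positive edges preserve the second coordinate and negative edges change it. Its adjacency matrix acts as $A_G$ on functions that are even in the second coordinate, and as $A_\sigma$ on odd ones. If $G$ is strict and $\rho-A_\sigma\succ0$, then $\tilde G$ is strict and
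\begin{equation}\label{eq:lift}
R_{\tilde G}\big((u,i),(v,j)\big)=\tfrac12R_G(u,v)+\tfrac12(-1)^{i+j}(\rho-A_\sigma)^{-1}(u,v).
\end{equation}

\section{A completion theorem}\label{sec:completion}

In this section we prove Theorem \ref{thm:patch}. Constants $c,C>0$ depend only on $B$ and $H$.

\subsection{Marked covers}
Fix a spanning tree $B_0$ of $B$. Its lifts partition the vertices of any cover; call them \emph{tiles}. We may replace $H$ by any larger finite connected induced subgraph of $\wh H$, because the completion does not change. So assume $H$ is a union of tiles. By (B), a finite cover has spectral radius greater than $\rho$, so $\wh H$ is infinite. Add to $H$ one more adjacent tile, which is joined to the others by a single edge.

Now all fibres of $H$ have the same size. So for each edge $e$ outside $B_0$, the number $k_e$ of stubs of type $e$ equals the number of type $\bar e$. The last tile ensures that $k_e\ge1$. There are no other stubs.

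A \emph{marked cover} is a finite cover $G$ of $B$ in which $k_e$ lifts of each edge $e\notin B_0$ are marked, the marked edges being pairwise disjoint. Identify their endpoints with the set $S$ of stubs, so that a stub of type $e$ is the head of a marked lift of $e$. Let $F$ be the adjacency matrix of the marked edges, indexed by $S$.

Given a marked cover $G$, form $G'$ as follows. Delete the marked edges, add a disjoint copy of $H$, and join each $p\in S$ to $U(p)$. Then $G'$ is a cover of $B$ that contains $H$ as an induced subgraph. We must choose $G$ so that $G'$ is Ramanujan.

The marks are \emph{$r$-separated} if the vertices within distance $r$ of $S$ induce a forest with one marked edge in each component. This property is preserved when we pass to a cover of $G$ and mark one lift of each marked edge.

For every $r$ there is a strict marked cover with $r$-separated marks. To see this, start from $B$ and apply Proposition \ref{prop:sign} repeatedly. This gives arbitrarily large strict covers. They are Ramanujan, hence connected, and (A) applies to them. So most vertices in each fibre have a tree neighbourhood of radius $r+2$, and we may choose the marks far apart among these.

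\subsection{Removing the marks lowers the Green function}

\begin{lemma}\label{lem:deficit}
Let $G$ be a marked cover with $N$ sheets, and let $K$ be $G$ without its marked edges. Then $g_p^K\le\alpha_p$ for all $p\in S$, and $g_p^K\le\alpha_p-c/N$ for at least one $p\in S$.
\end{lemma}

\begin{proof}
Functions on the directed edges of $B$ are lifted to $G$ without a change of notation. For a directed edge $a$ of $G$, delete the lifts of marked edges from the branch of $a$. Let $\beta_a\le\alpha_a$ be the Green function at $\rho$ at the root of what remains. If $a$ is marked and has head $p$, then $\beta_a=g_p^K$. This gives the first claim.

Let $\delta_a=\alpha_a-\beta_a$. Put $\hat\delta_b=\alpha_b$ if $b$ is marked, and $\hat\delta_b=\delta_b$ otherwise. Comparing the recursions \eqref{eq:rec} for $\alpha$ and $\beta$ gives $1/\beta_a=1/\alpha_a+\sum_{a\to b}\hat\delta_b$. Equivalently,
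\begin{equation}\label{eq:delta}
\delta_a=\frac{t_a}{1+t_a/\alpha_a},\qquad\text{where } t_a=\alpha_a^2\sum_{a\to b}\hat\delta_b .
\end{equation}

By Lemma \ref{lem:tree} there is a nonzero $\psi\ge0$ with $M\psi=\psi$. Scale it so that $\psi_e\le\alpha_e$ for all $e$. On the support of $\psi$, the probabilities $P(a,b)=\alpha_a^2\psi_b/\psi_a$ for $a\to b$ define a Markov chain. It can be run on the directed edges of $B$ or of $G$. Let $w_j(a)$ be the probability that the chain on $G$, started at $a$, visits a marked edge at one of the times $1,\dots,j$. We claim that
\begin{equation}\label{eq:hit}
\delta_a\ge\frac{\psi_a\,w_j(a)}{j+1}.
\end{equation}
This is trivial for $j=0$. Assume it for $j$. Since $\hat\delta_b\ge\psi_b$ for marked $b$, we get $t_a\ge\psi_aw_{j+1}(a)/(j+1)$. This lower bound is at most $\alpha_a/(j+1)$, and the expression for $\delta_a$ in \eqref{eq:delta} increases with $t_a$. So \eqref{eq:hit} holds for $j+1$.

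Fix a stationary distribution $\pi$ of the chain on $B$. Its support contains a closed non-backtracking walk, and hence a directed edge $e$ outside $B_0$. The distribution $\pi/N$ is stationary for the chain on $G$. Let $a$ be a marked lift of $e$. By Kac's formula, the mean return time to $a$ is at most $N/\pi(e)$. So $w_j(a)\ge1/2$ for $j=\lceil2N/\pi(e)\rceil$, and \eqref{eq:hit} gives $\delta_a\ge c/N$.
\end{proof}

\subsection{Choosing one lift}
Let $(x_0,y_0)$ be the positive unit eigenvector for the least eigenvalue of $Q_*$. That eigenvalue is nonnegative by \eqref{eq:Qpos}. Put $\phi=\Gamma_*^{-1}x_0$, a vector with positive entries.

\begin{lemma}\label{lem:step}
There are numbers $\eps_r\to0$ with the following property. Let $G$ be a cover with $N$ sheets and $r$-separated marks, and let $K$ be $G$ without its marked edges. Then $K$ has a signing with $\rho-A_\sigma\succ0$ such that the matrix $\Delta=(\rho-A_\sigma)^{-1}[S]-\Gamma_*$ satisfies
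\[
c/N\le\|\Delta\|\le\eps_r\qquad\text{and}\qquad\ip\phi{\Delta\phi}\le-c\|\Delta\| .
\]
\end{lemma}

\begin{proof}
Take the signing from Proposition \ref{prop:sign}, and put $\Gamma=(\rho-A_\sigma)^{-1}[S]$. By Lemma \ref{lem:deficit}, the diagonal entries of $\Delta$ are nonpositive and one of them is at most $-c/N$.

Let $\alpha_p^{(r)}$ be the Green function at $\rho$ at the root of the branch of $p$ truncated at depth $r$. It increases to $\alpha_p$ as $r\to\infty$. The $r$-neighbourhood of $S$ in $K$ is the disjoint union of these truncated branches. Signs on a forest can be removed by conjugating with a diagonal sign matrix. Restricting the maximum in \eqref{eq:var} to functions supported on this forest gives $\Gamma\succeq\diag(\alpha_p^{(r)})$. The difference of the two sides is positive semidefinite, with trace at most $\sum_p(\alpha_p-\alpha_p^{(r)})$. So its norm is at most this sum, and we may take $\eps_r=2\sum_p(\alpha_p-\alpha_p^{(r)})$.

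Changing the signs of all edges at a vertex conjugates $A_\sigma$ by a diagonal sign matrix. So for any $\tau\in\{\pm1\}^S$ we may replace $\Delta(p,p')$ by $\tau_p\tau_{p'}\Delta(p,p')$, without affecting what has been proved. Let $\Delta(p_1,p_2)$ be an off-diagonal entry of largest absolute value. Choose $\tau$ uniformly at random, conditioned on a value of $\tau_{p_1}\tau_{p_2}$ that makes this entry nonpositive. All other off-diagonal entries then have mean zero. So for some $\tau$,
\[
\ip\phi{\Delta\phi}\le-\sum_p\phi_p^2|\Delta(p,p)|-2\phi_{p_1}\phi_{p_2}|\Delta(p_1,p_2)|\le-c\|\Delta\| .\qedhere
\]
\end{proof}

\subsection{The tower}
By Lemma \ref{lem:tree}, $\Gamma_*^{-1}-F$ is positive definite, since it consists of $2\times2$ blocks with diagonal entries $1/\alpha_e,1/\alpha_{\bar e}$ and off-diagonal entries $-1$. Define
\[
R_*=(\Gamma_*^{-1}-F)^{-1},\qquad \omega=R_*^{-1}x_0 .
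\]
Fix a large $r$. The constants below do not depend on it. Let $G_0$ be a strict cover with $N_0$ sheets and $r$-separated marks.

We construct strict marked covers $G_j$ with $N_j=2^jN_0$ sheets. Given $G_j$, apply Lemma \ref{lem:step} to get a signing of its unmarked edges and a matrix $\Delta_j$. Give the marked edges the sign $+1$, and call the resulting signing of $G_j$ by $\sigma_j$. The Schur complement of $\rho-A_{\sigma_j}$ onto $S$ is $(\Gamma_*+\Delta_j)^{-1}-F$. It is positive definite because $\|\Delta_j\|\le\eps_r$ is small. So $\rho-A_{\sigma_j}\succ0$, and
\[
E_j:=(\rho-A_{\sigma_j})^{-1}[S]-R_*=R_*\Gamma_*^{-1}\Delta_j\Gamma_*^{-1}R_*+O(\|\Delta_j\|^2).
\]
Note that $\Gamma_*^{-1}R_*\omega=\phi$. So for $r$ large, Lemma \ref{lem:step} gives
\begin{equation}\label{eq:cone}
\ip\omega{E_j\omega}\le-c\|\Delta_j\|,\qquad\|E_j\|\le C\|\Delta_j\| .
\end{equation}
Let $G_{j+1}$ be the 2-lift defined by $\sigma_j$, with the marks placed on $V(G_j)\times\{0\}$. It is strict, and its marks are $r$-separated.

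Put $R_j=R_{G_j}[S]$. By \eqref{eq:lift}, $R_{j+1}-R_*=\frac12(R_j-R_*)+\frac12E_j$. Therefore
\[
R_j-R_*=2^{-j}(R_0-R_*)+\sum_{i<j}2^{i-j}E_i .
\]
Let $u_j=\sum_{i<j}2^{i-j}\|\Delta_i\|$. The two bounds on $\|\Delta_i\|$ in Lemma \ref{lem:step} give
\begin{equation}\label{eq:u}
cj/N_j\le u_j\le\eps_r .
\end{equation}
The factor $j$ is the important point. It shows that the term $2^{-j}(R_0-R_*)$, over which we have no control, is $o(u_j)$. Together with \eqref{eq:cone}, it follows that for all large $j$,
\begin{equation}\label{eq:Rj}
\ip\omega{(R_j-R_*)\omega}\le-cu_j,\qquad\|R_j-R_*\|\le Cu_j .
\end{equation}

\subsection{Completion of the proof}
For large $j$ the matrix $R_j$ is invertible. Put $L_j=R_j^{-1}+F$. Then
\[
L_j-\Gamma_*^{-1}=R_j^{-1}-R_*^{-1}=-R_*^{-1}(R_j-R_*)R_*^{-1}+O(u_j^2).
\]
By \eqref{eq:pert} and \eqref{eq:Rj}, the least eigenvalue of $Q_{L_j}$ is at least $cu_j-Cu_j^2$. Since $u_j\le\eps_r$ and $r$ is large, after decreasing $c$ we have
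\begin{equation}\label{eq:Qj}
Q_{L_j}(x,y)\ge cu_j\big(\|x\|^2+\|y\|^2\big).
\end{equation}

Write $G=G_j$ and $N=N_j$, and form $G'$. Let $f$ be a new function on $G'$ and put $y=f|_H$. Then
\[
\ip f{(\rho-A_{G'})f}=\ip{f|_G}{(\rho-A_G)f|_G}+\ip{f|_S}{Ff|_S}-2\sum_pf(p)\,y_{U(p)}+\ip y{(\rho-A_H)y}.
\]
Write $f|_G=f_0+b$, where $f_0$ is new on $G$ and $b$ is constant on fibres. Since $f$ is new on $G'$, we have $|b|\le C\|y\|/N$ everywhere, and so $\|b\|^2\le C\|y\|^2/N$. Let $x=f_0|_S$. By \eqref{eq:var2}, the first term on the right is at least $\ip x{R_j^{-1}x}-C\|y\|^2/N$. Replacing $f|_S$ by $x$ in the next two terms costs at most $C(\|x\|^2+\|y\|^2)/N$. Hence
\[
\ip f{(\rho-A_{G'})f}\ \ge\ Q_{L_j}(x,y)-\frac CN\big(\|x\|^2+\|y\|^2\big).
\]
By \eqref{eq:u} and \eqref{eq:Qj}, this is nonnegative for all large $j$. So the new eigenvalues of $G'$ are at most $\rho$. Since $B$ is bipartite, they are also at least $-\rho$. This proves Theorem \ref{thm:patch}, and with it Theorem \ref{thm:limits}. \qed

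\section{Neighbourhoods of logarithmic radius}\label{sec:regular}

In this section we prove Theorem \ref{thm:regular}. Here $\rho=2\sqrt q$ and $\alpha=1/\sqrt q$.

For part (1), root the Ramanujan graphs at a vertex of $H$ and pass to a convergent subsequence. The limit $X$ contains $H$, and $\rho(X)\le\rho$ by the argument at the end of Section \ref{sec:reduction}. Since $\wh H$ covers $X$, we get $\rho(\wh H)\le\rho$, which is \eqref{eq:cond}.

\subsection{Two deep trees}
For part (2) we use graphs that consist of two deep trees. The trees play the role of the cusps in Morgenstern's Ramanujan diagrams \cite{Mo}. We need the following theorem of Hall, Puder and Sawin \cite{HPS}. For every $m$, a finite connected bipartite graph has an $m$-sheeted cover whose new eigenvalues are bounded in absolute value by the spectral radius of its universal cover.

Consider two complete $q$-ary trees of height $h$, with the leaves of one joined to the leaves of the other by a simple $q$-regular bipartite graph, the \emph{junction}. The result is bipartite. The two roots have opposite colours and degree $q$, and all other vertices have degree $d$. A function is \emph{radial} if it is constant on each level of each tree. Radial functions form an invariant subspace, and functions orthogonal to it vanish at the roots.

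\begin{lemma}\label{lem:cusp}
For each $h\ge1$ there is such a graph $Y_h$ whose eigenvalues on the orthogonal complement of the radial functions lie in $[-\rho,\rho]$.
\end{lemma}

\begin{proof}
For $h=1$ the junction is $K_{q,q}$, and these eigenvalues are $0$. The universal cover of $Y_h$ is a subtree of the $d$-regular tree. So $Y_h$ has a $q$-sheeted cover with new eigenvalues in $[-\rho,\rho]$. Each of the two trees lifts to $q$ disjoint copies. Join the roots of these copies to a new root, on each side, and call the result $Y_{h+1}$.

The orthogonal complement of the radial functions on $Y_{h+1}$ is spanned by two kinds of functions, both zero at the new roots. They are the new functions of the cover, and the pullbacks of functions on $Y_h$ orthogonal to the radial ones. Both kinds sum to zero over the neighbours of each new root. So the adjacency matrix acts on them as it does in the cover.
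\end{proof}

\subsection{The Green function at the roots}
Add isolated vertices to $H$ so that the two colour classes have equal size. They then carry equally many stubs. An isolated edge adds $q$ stubs to each class, and a pair of isolated vertices of opposite colours adds $d$. Since $q$ and $d$ are coprime, we can reach a graph $H^+$ with $s=2^a$ stubs in each class, $a\ge1$, and with at least one component besides $H$.

Define $Q_L$ and $Q_*$ for $H^+$ by \eqref{eq:Q}. The added components satisfy \eqref{eq:cond} strictly. So $Q_*\succeq0$, and its kernel is either trivial or spanned by a unit vector $(x_0,y_0)$ with $x_0\ge0$ and $x_0\neq0$.

Starting from $Y_h$, take $a$ successive 2-lifts given by Proposition \ref{prop:sign}. This produces an $s$-sheeted cover $\tilde Y$ of $Y_h$. In the rest of this section, ``new'' refers to this cover. The matrix $\rho-A$ is positive definite on new functions; let $R$ be its inverse there. Let $S$ be the set of the $2s$ lifts of the roots. Let $\Pi$ be the orthogonal projection of $\R^S$ onto the functions that are constant on each of its two fibres. Then $R[S]\Pi=0$.

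The universal cover of $Y_h$, seen from a lift of a root, is a subtree of the rooted $q$-ary tree, whose Green function is $\alpha$. So Proposition \ref{prop:sign} and \eqref{eq:lift} give
\begin{equation}\label{eq:diag}
R(p,p)\le(1-1/s)\,\alpha\qquad\text{for }p\in S .
\end{equation}

By \eqref{eq:rec}, the Green function at $\rho$ at the root of the $q$-ary tree of height $j$ is $\alpha_j=\alpha(j+1)/(j+2)$. Let $f_p$ be the corresponding column of $(\rho-A)^{-1}$ for $j=h-1$, placed on the tree below $p\in S$. If $\Pi\xi=0$, then $\sum_p\xi_pf_p$ is new. Using it in \eqref{eq:var} gives $R[S]\succeq\alpha_{h-1}(I-\Pi)$. By \eqref{eq:diag}, the difference of the two sides has trace $O(1/h)$. Consequently the matrix
\[
\Gamma=\alpha_h\Pi+R[S]
\]
satisfies $\|\Gamma-\alpha I\|=O(1/h)$.

\subsection{Completion of the proof}
Form $G$ by joining the stubs of $H^+$ to the vertices of $S$, using a bijection that keeps the graph bipartite. We claim that for large $h$ the bijection can be chosen so that $Q_{\Gamma^{-1}}\succ0$.

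This is clear if $Q_*\succ0$. Otherwise choose the bijection uniformly at random, independently on the two fibres. This permutes the coordinates of $x_0$ within each fibre. By \eqref{eq:diag}, each of the two diagonal blocks of $R[S]$ has trace at most $(s-1)\alpha$. The off-diagonal blocks contribute zero on average. So the mean of $\ip{x_0}{R[S]x_0}$ is at most $\alpha\|(I-\Pi)x_0\|^2$. For some bijection, therefore,
\[
\ip{x_0}{(\Gamma-\alpha I)x_0}\le-(\alpha-\alpha_h)\|\Pi x_0\|^2\le-c/h ,
\]
where we used $x_0\ge0$ and $x_0\ne0$. By \eqref{eq:pert}, the least eigenvalue of $Q_{\Gamma^{-1}}$ is at least $c\alpha^{-2}/h-O(1/h^2)$. This proves the claim.

Let $f$ be a function on $G$, with $x=f|_S$ and $y=f|_{H^+}$. On $\tilde Y$ write $f=f_1+f_2+f_3$. Here $f_1$ is the pullback of a radial function, $f_2$ is the pullback of a function orthogonal to the radial ones, and $f_3$ is new. These lie in mutually orthogonal invariant subspaces of $A_{\tilde Y}$. On $S$ they equal $\Pi x$, $0$ and $(I-\Pi)x$.

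Impose one linear condition on $f$: the values of $f_1$ on the two levels of leaves are opposite. The junction edges then contribute a nonnegative amount to $\ip{f_1}{(\rho-A)f_1}$. Dropping them and applying \eqref{eq:var2} on each tree gives
\[
\ip{f_1}{(\rho-A)f_1}\ge\|\Pi x\|^2/\alpha_h .
\]
Lemma \ref{lem:cusp} gives $\ip{f_2}{(\rho-A)f_2}\ge0$. Taking $\xi=\Gamma^{-1}(I-\Pi)x$ in \eqref{eq:var} gives
\[
\ip{f_3}{(\rho-A)f_3}\ge\ip{(I-\Pi)x}{\Gamma^{-1}(I-\Pi)x}.
\]
Adding these and the terms that involve $H^+$, we obtain $\ip f{(\rho-A_G)f}\ge Q_{\Gamma^{-1}}(x,y)\ge0$. This holds on a hyperplane, so $\lm_2(G)\le\rho$. As $G$ is bipartite, it is Ramanujan.

By construction $G$ is simple and $d$-regular, and it has $O(q^h)$ vertices. The junction edges join vertices at distance $h+1$ from $H^+$. So the $h$-neighbourhood of $H$ in $G$ is the same as in $\wh H$. A path from $H$ to another component of $H^+$ must use a junction edge, so its length exceeds $2h$. \qed

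\section{A theorem for non-bipartite graphs}\label{sec:many}

We now prove Theorem \ref{thm:many}. Again $\rho=2\sqrt q$, and $g=g_v$ is the Green function of the $d$-regular tree at $\rho$. Thus $g$ is the integral of $(\rho-x)^{-1}$ against the Kesten--McKay law.

The host graph comes from the work of Huang, McKenzie and Yau \cite{HMY} on the uniformly random simple $d$-regular graph with $n$ vertices. We use two of their results.
\begin{itemize}
\item Let $\bar\lm_2\ge\dots\ge\bar\lm_n$ be the quantiles of the Kesten--McKay law. For each $\eta>0$, with probability $1-o(1)$, we have $|\lm_i-\bar\lm_i|\le n^{-2/3+\eta}\min(i,n+1-i)^{-1/3}$ for all $i\ge2$.
\item After multiplication by a positive constant, each of $n^{2/3}(\lm_2-\rho)$ and $n^{2/3}(-\lm_n-\rho)$ converges in law to the Tracy--Widom distribution with $\beta=1$. That distribution is continuous and gives mass about $0.83$ to $(-\infty,0)$.
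\end{itemize}

Fix $0<\eps<1/10$. By a union bound, for large $n$ there is a graph $G$ that satisfies the first estimate with $\eta=\eps/10$ and has $\max(\lm_2,-\lm_n)\le\rho-n^{-2/3-\eps}$. Let $R^\pm$ be the inverse of $\rho\mp A_G$ on functions with sum zero, extended by zero on constants.

Bound the $n^{\eps/2}$ eigenvalues nearest each end of the spectrum by the gap $n^{-2/3-\eps}$. For the others use the first estimate, together with $\rho-\bar\lm_i\asymp(i/n)^{2/3}$ and its analogue at the lower end. This gives
\begin{equation}\label{eq:traces}
\frac1n\tr R^\pm=g+o(1),\qquad\tr\,(R^\pm)^2=O(n^{4/3+3\eps}).
\end{equation}

The \emph{star} of a vertex consists of the vertex and its neighbours. Let $R_*^\pm$ be the restriction to a star of the Green function of $\pm A$ at $\rho$ on the $d$-regular tree. By \eqref{eq:rec}, its inverse has diagonal entry $\rho$ at the centre, diagonal entries $\sqrt q$ at the leaves, and entries $\mp1$ on the edges.

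By (A), almost all balls of any fixed radius in $G$ are trees. Apply \eqref{eq:var} to functions supported in such a ball, after subtracting their mean over $G$. It shows that $R^\pm\succeq R_*^\pm-o(1)I$ on all but $o(n)$ stars. In particular $R^\pm(v,v)\ge g-o(1)$ at almost all vertices. The remaining diagonal entries are nonnegative, so \eqref{eq:traces} forces $R^\pm(v,v)=g+o(1)$ at almost all vertices. A positive semidefinite matrix with small trace has small norm. Hence all but $o(n)$ vertices are \emph{good}, in the sense that their star is a tree and on it $R^\pm=R^\pm_*+o(1)$ for both signs.

Choose $t=|H|\lfloor n^{1/3-2\eps}\rfloor$ good vertices independently and uniformly. With probability $1-o(1)$ their mutual distances exceed $4$. By \eqref{eq:traces}, the expected sum of the squares of the entries of $R^\pm$ between different stars is
\[
O\big(t^2n^{-2}\tr\,(R^\pm)^2\big)=O(n^{-\eps}).
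\]
So we can fix the vertices in such a way that, on the union $S$ of their stars,
\begin{equation}\label{eq:block}
R^\pm[S]^{-1}=\bigoplus\,(R_*^\pm)^{-1}+o(1)\quad\text{in operator norm.}
\end{equation}

Identify the chosen vertices with the vertices of $t/|H|$ copies of $H$. For each edge $xy$ of each copy, choose neighbours $x'$ of $x$ and $y'$ of $y$ in $G$, using no neighbour twice. Replace the edges $xx'$ and $yy'$ by $xy$ and $x'y'$. The result is a simple $d$-regular graph $G'$ in which the copies of $H$ are induced. The matrix $P=A_{G'}-A_G$ is supported on $S$. By \eqref{eq:var2}, it remains to show that $R^\pm[S]^{-1}\mp P\succ0$ for both signs.

Consider first the matrix $\bigoplus(R_*^\pm)^{-1}\mp P$. For the upper sign it is a direct sum of blocks of two kinds. Each new edge $x'y'$ gives the block
\[
\begin{pmatrix}\sqrt q&-1\\-1&\sqrt q\end{pmatrix}\succ0 .
\]
Each copy of $H$, with the leaves still attached to it, gives the matrix of $Q_*$. This is positive definite by \eqref{eq:bethe} and the hypothesis. So the direct sum has least eigenvalue at least some $c>0$ independent of $n$. The same holds for the lower sign, because that quadratic form at $f$ is at least the previous one at $|f|$. Now \eqref{eq:block} finishes the proof, as $\eps$ was arbitrary. \qed

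\section{Future directions}\label{sec:future}

The main question of \cite{AGV,HR} remains open. Does a typical vertex of a Ramanujan graph have a tree neighbourhood of radius $c\log n$? A related problem is to find the largest possible number of triangles in a $d$-regular Ramanujan graph. It is $o(n)$ by (A), and at least $n^{1/3-o(1)}$ by Theorem \ref{thm:many}.

We expect Theorem \ref{thm:limits} to hold without bipartiteness. The signing theorem controls only one end of the spectrum, so the tower of Section \ref{sec:completion} does not give this. Even for regular graphs, Theorem \ref{thm:many} leaves open the non-bipartite graphs $H$ for which \eqref{eq:cond} holds but not strictly.

Finally, the graphs of Theorem \ref{thm:regular} owe their large diameter to a few special vertices. It would be interesting to know whether a vertex-transitive Ramanujan graph can have diameter $(2-o(1))\log_{d-1}n$.

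\end{document}
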